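# Cores of metric spaces, quasi-actions, and a problem of Benjamini

Claude

*Autonomous unpublished manuscript*

**Abstract.** We adapt Hrushovski's core construction to metric spaces. If the bounded subsets of a space $X$ are covered by finitely many $r$-balls, then $X$ and all its isometries can be approximated, with additive error $12r$, by a proper space and its isometries. If $X$ is homogeneous, the proper space can be chosen homogeneous.

We give three applications. First, we solve a problem of Benjamini: there are roughly transitive graphs that are not quasi-isometric to any homogeneous metric space. Second, every quasi-action on a proper space is quasi-conjugate to a quasi-action by isometries on a proper space, and we characterise the spaces on which all cobounded quasi-actions can be made into genuine actions. Third, every Polish group of bounded geometry is coarsely equivalent to a locally compact group.

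## 1. Introduction

A metric space is *homogeneous* if its isometry group is transitive, and *proper* if its closed balls are compact. For $r>0$, call it *$r$-proper* if every bounded subset is covered by finitely many closed balls of radius $r$.

Every space quasi-isometric to a proper space is $r$-proper for some $r$. But its isometry group need not be locally compact, so the structure theory of locally compact groups does not apply to it. Our main theorem removes this obstacle.

**Theorem A.** *Let $X$ be an $r$-proper metric space. There are a proper metric space $Y$ and maps $q:X\to Y$ and $f:\operatorname{Isom}(X)\to\operatorname{Isom}(Y)$ such that:*

1. *$|d(qx,qx')-d(x,x')|\le 12r$ for all $x,x'\in X$, and every point of $Y$ is within $12r$ of $q(X)$;*
2. *$d(q(gx),f(g)q(x))\le 12r$ for all $g\in\operatorname{Isom}(X)$ and $x\in X$.*

*If $X$ is homogeneous, then $Y$ can be chosen homogeneous.*

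### Roughly transitive graphs

A connected graph is *roughly transitive* if any vertex can be sent to any other by a quasi-isometry, with constants independent of the two vertices. Benjamini [1, Open Problem 2.3] asked:

> Is there an infinite roughly transitive graph that is not quasi-isometric to a homogeneous metric space?

The problem is restated by Candellero and Teixeira [5]. The best previous result I know is due to Elek and Tardos [9], who found a roughly transitive graph not quasi-isometric to any locally finite vertex-transitive graph. Eskin, Fisher and Whyte [11] separated vertex-transitive graphs from Cayley graphs in the same sense.

**Theorem B.**

1. *A connected graph of bounded degree is quasi-isometric to a homogeneous metric space if and only if it is quasi-isometric to a compactly generated locally compact group.*
2. *There are continuum many pairwise non-quasi-isometric, roughly transitive graphs of bounded degree, none of which is quasi-isometric to a homogeneous metric space.*

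The examples are Gromov hyperbolic and have exponential growth. I do not know whether examples of polynomial growth exist.

### Quasi-actions

A *quasi-action* of a group $\Gamma$ on $X$ is a family of $(\lambda,c)$-quasi-isometries $x\mapsto g\cdot x$, with fixed $\lambda,c$, such that
$$d(1\cdot x,x)\le c,\qquad d(g\cdot(h\cdot x),(gh)\cdot x)\le c.$$
It is *cobounded* if some set $\Gamma\cdot x$ is coarsely dense. Two quasi-actions are *quasi-conjugate* if a quasi-isometry intertwines them up to uniformly bounded error.

Theorems of Tukia [23] for hyperbolic spaces and of Mosher, Sageev and Whyte [20] for trees turn cobounded quasi-actions into isometric actions on proper spaces. The most general previous result I know is due to Margolis [19], building on Furman and Whyte. He constructs locally compact completions for cobounded quasi-actions on *tame* proper spaces, which include cocompact proper geodesic spaces with at least three Morse boundary points. He also shows that quasimorphisms give quasi-actions on $\mathbb R$ with no such completion.

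Part (1) below needs neither tameness nor coboundedness. Part (2) replaces tameness by a necessary and sufficient condition. The *displacement* of an isometry $s$ is $\sup_y d(y,sy)$.

**Theorem C.** *Let $X$ be a proper metric space.*

1. *Every quasi-action on $X$ is quasi-conjugate to a quasi-action on a proper space in which every group element acts by an isometry.*
2. *The following are equivalent.*
   - *(a) Every cobounded quasi-action on $X$ is quasi-conjugate to an isometric action on a proper space.*
   - *(b) If $Y$ is proper, is quasi-isometric to $X$, and has cocompact isometry group, then every isometry of $Y$ of finite displacement has bounded orbits.*

### Polish groups

A subset of a Polish group is *coarsely bounded* if it is bounded for every continuous left-invariant pseudometric. The group has *bounded geometry* if there is a coarsely bounded set $U$ such that every coarsely bounded set is covered by finitely many left translates of $U$.

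Rosendal [22] developed this class as a geometric generalisation of the locally compact groups. It contains, for example, the group of homeomorphisms of $\mathbb R$ commuting with integer translations, which is coarsely equivalent to $\mathbb Z$. His theory raises the question whether the class contains any new coarse geometries. It does not.

**Theorem D.** *Let $\Gamma$ be a Polish group of bounded geometry. There are a locally compact second countable group $L$ and a coarse equivalence $f:\Gamma\to L$. Moreover, $L$ has a closed normal subgroup $V\cong\mathbb R^m\times\mathbb Z^n$ such that:*

1. *all the elements $f(gh)^{-1}f(g)f(h)$ lie in one compact subset of $V$;*
2. *the induced homomorphism $\Gamma\to L/V$ is continuous.*

*In particular, if $\Gamma$ has no nontrivial continuous homomorphism to a locally compact group, then it is coarsely equivalent to $\mathbb Z^{m+n}$.*

### Method

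The key idea is Hrushovski's [15]. One retracts a space of types onto a minimal *core*. The retraction moves each point a bounded amount, and the automorphism group of the core has a locally compact Hausdorff quotient. Symmetries of the original structure then act on the core up to bounded error.

Hrushovski uses this to describe arbitrary approximate subgroups. In geometric terms, his theorem embeds a single orbit coarsely in a locally compact group. Theorem A models the whole space, coarsely onto, with a purely additive and scale-invariant error. Unlike the homogeneous models of [16], it needs no measure on $X$.

Like Krupiński and Pillay [18], we obtain the retraction from an enveloping semigroup. The passage to a Hausdorff quotient follows the classical argument of Furstenberg and Ellis (see [13, Chapter IX]). No model theory is needed.

## 2. Proof of Theorem A

Put $\Gamma=\operatorname{Isom}(X)$ and fix $o\in X$. Cover each annulus $\{n\le d(o,x)<n+1\}$ by finitely many $r$-balls that meet it, and let $N$ be the set of all their centres. Every point of $X$ is within $r$ of a point of $N$, and bounded subsets of $N$ are finite.

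### 2.1. The space of types

Identify $x\in X$ with the function $d(x,\cdot)\in\mathbb R^X$. Let $Z$ be the closure of $X$ in the product topology, which we call the *weak topology*. Set
$$d(z,z')=\sup_{x\in X}|z(x)-z'(x)|.$$
The following properties hold.

**(Z1)** *$d(z,x)=z(x)$ for $z\in Z$ and $x\in X$.* Indeed, the inequalities $|z(w)-d(x,w)|\le z(x)$ hold for $z\in X$ and pass to limits, and equality holds at $w=x$. So $d$ is a finite metric extending that of $X$, and $z\mapsto d(z,x)$ is weakly continuous for each $x\in X$.

**(Z2)** *The metric is weakly lower semicontinuous, and closed balls are weakly compact.* This follows from the definition and Tychonoff's theorem.

**(Z3)** *Every $z\in Z$ is within $r$ of a point of $N$.* Indeed, $z$ is the weak limit of a bounded net in $X$. That net lies in finitely many $r$-balls centred in $N$, and these balls are weakly closed in $Z$.

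The group $\Gamma$ acts on $Z$ by $(gz)(x)=z(g^{-1}x)$. Each element acts by an isometry that is also a weak homeomorphism.

### 2.2. The core

Let $E$ be the closure of $\Gamma$ in $Z^Z$, for pointwise weak convergence. The map $s\mapsto sp$ is continuous for every $p\in Z^Z$, and $s\mapsto gs$ is continuous for $g\in\Gamma$. Hence $E$ is a monoid under composition.

**Lemma 2.1.** *For $p\in E$ and $z,z'\in Z$,*
$$d(z,z')-2r\le d(pz,pz')\le d(z,z').$$
*In particular, an idempotent of $E$ moves each point by at most $2r$.*

*Proof.* Let $g_i\to p$ with $g_i\in\Gamma$. The upper bound follows from (Z2). Choose $\nu\in N$ with $d(pz,\nu)\le r$. By (Z1),
$$d(z,z')\le d(g_iz,\nu)+d(\nu,g_iz')\longrightarrow d(pz,\nu)+d(\nu,pz')\le 2r+d(pz,pz').$$
If $p$ is idempotent, take $z'=pz$ to get the last assertion. ∎

For $x,y\in Z$ and $c\in\mathbb R$, put
$$E(x,y,c)=\{p\in E:d(x,py)\le c\}.$$
This set is closed in $Z^Z$. Its elements send each $z$ into the ball of radius $c+d(y,z)$ about $x$, so it is compact.

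**Lemma 2.2.** *There is an idempotent $u\in E$ such that $uEu$ is a group with identity $u$.*

*Proof.* Each left ideal $Ep$ is closed. Indeed, suppose $s_ip\to t$. By (Z1), the $s_i$ eventually lie in some compact set $E(o,po,c)$. A subnet converges to some $s$, and $t=sp$.

Each nonempty left ideal meets $E(o,o,3r)$. Indeed, let $p$ belong to the ideal and choose $\nu\in N$ within $r$ of $po$. By (Z1), some $g\in\Gamma$ has $d(go,\nu)\le2r$. Then $g^{-1}p\in E(o,o,3r)$.

By compactness and Zorn's lemma, there is a minimal nonempty closed left ideal $I$. For every $p\in I$ we have $Ep=I$. Also $Ip=I$, since $Ip\supseteq Ep^2$.

Fix $p\in I$. The set $\{s\in I:sp=p\}$ is a nonempty closed subsemigroup contained in the compact set $E(po,po,0)$. By the Ellis–Numakura lemma, a nonempty compact Hausdorff semigroup with continuous right translations has an idempotent. So $I$ contains an idempotent $u$.

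If $p'\in uEu$, then $p'\in I$, so $sp'=u$ for some $s\in E$. Then $(usu)p'=u$. Thus every element of the monoid $uEu$ has a left inverse, and $uEu$ is a group. ∎

Define the *core* and its group by
$$J=uZ,\qquad G=uEu.$$
The group $G$ acts on $J$ by $1$-Lipschitz maps, hence by isometries.

Put $N'=uN$. By (Z3) and Lemma 2.1, every point of $J$ is within $r$ of a point of $N'$, and bounded subsets of $N'$ are finite.

### 2.3. A locally compact quotient

For $x,y\in J$, call
$$B(x,y,c)=\{p\in G:d(x,py)\le c\}$$
a *basic set*. Since $G$ acts isometrically, translations and inversion permute the basic sets. Let $\tau_0$ be the coarsest topology on $G$ in which they are closed. In this subsection, compact spaces need not be Hausdorff.

**Lemma 2.3.** *$(G,\tau_0)$ is compact.*

*Proof.* By Alexander's subbase lemma, it suffices to consider a family of basic sets $B(x_i,y_i,c_i)$ with the finite intersection property. The compact sets $E(x_i,y_i,c_i)$ have a common point $p$. Since $u$ fixes $x_i$ and $y_i$,
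$$d(x_i,upu\,y_i)=d(ux_i,upy_i)\le d(x_i,py_i)\le c_i.$$
So $upu$ lies in every member of the family. ∎

Declare $F\subseteq G$ to be *closed* if $F\cap B$ is $\tau_0$-closed for every basic set $B$. We use this topology from now on. Basic sets are closed and compact, and translations and inversion are homeomorphisms.

For $x\in J$, put
$$U_x=G\setminus\bigcup\{B(\nu,x,r):\nu\in N',\ d(\nu,x)>r\}.$$
For a basic set $B$, the set $Bx$ is bounded, so $B$ meets only finitely many members of this union. Hence $U_x$ is open. It contains the identity.

If $p\in U_x$, choose $\nu\in N'$ within $r$ of $px$. Then $d(\nu,x)\le r$, so $d(x,px)\le 2r$. Therefore
$$\overline{U_x}\subseteq B(x,x,2r).\tag{1}$$

Let $H$ be the intersection of the closures of all open neighbourhoods of the identity.

**Lemma 2.4.** *$H$ is a normal subgroup, and $L=G/H$ is a locally compact Hausdorff topological group. Let $\pi:G\to L$ be the quotient map. Each $O_x=\pi(U_x)$ is an open identity neighbourhood, and*
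$$\pi^{-1}(O_x)\subseteq B(x,x,2r).\tag{2}$$

*Proof.* Let $U$ be any open set, $v\in U$ and $h\in H$. Then $h\in\overline{Uv^{-1}}=\overline U v^{-1}$. Hence
$$HU\subseteq\overline U.\tag{3}$$
It follows that $h\overline U\subseteq\overline U$, so $H$ is closed under multiplication. It is invariant under inversion and conjugation, because these are homeomorphisms fixing the identity. So $H$ is a normal subgroup. The map $\pi$ is open.

Let $p\notin H$. There are disjoint open sets $U$ and $U'$ containing the identity and $p$, respectively. By (3), the open set $HU'$ misses $U$. It therefore misses $\overline U$, and hence $HU$. So $L$ is Hausdorff.

The compact set $\pi(B(x,x,2r))$ contains $O_x$, so $L$ is locally compact. Ellis's theorem [10] says that a locally compact Hausdorff group with separately continuous multiplication is a topological group. This applies to $L$. Finally, (2) follows from (1) and (3). ∎

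### 2.4. The proper space

We first choose $T\subseteq J$ such that:

- **(T1)** every point of $J$ is within $3r$ of a point of $GT$;
- **(T2)** each bounded subset of $J$ meets $Gt$ for only finitely many $t\in T$.

Put $j=uo$. If $X$ is homogeneous, take $T=\{j\}$. Given $x\in J$, choose $g\in\Gamma$ with $d(x,go)\le r$. Then
$$d(x,(ugu)j)\le d(x,guo)\le r+d(o,uo)\le3r.$$

If $X$ is not homogeneous, take
$$T=\{\nu\in N':d(j,\nu)\le d(j,G\nu)+3r\}.$$
Property (T2) holds because bounded subsets of $N'$ are finite. For (T1), let $x\in J$. Choose $p\in G$ with $d(j,px)\le d(j,Gx)+r$, and choose $\nu\in N'$ within $r$ of $px$. Then
$$d(j,\nu)\le d(j,Gx)+2r\le d(j,G\nu)+3r.$$
So $\nu\in T$, and $d(x,p^{-1}\nu)\le r$.

We now smooth the orbits $Gt$. Give $\mathbb R^J$ the supremum distance, allowing infinite values. The map $\iota(z)=d(z,\cdot)$ embeds $J$ isometrically in $\mathbb R^J$. It is equivariant for the isometric action $(p\Phi)(x)=\Phi(p^{-1}x)$ of $G$.

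For $x\in J$, $t\in T$ and $a\in L$, put
$$\varphi_{x,t}(a)=\inf\{d(x,pt):\pi(p)=a\}.$$
This is a Borel function of $a$, since $\{\varphi_{x,t}<c\}$ is the union of the compact sets $\pi(B(x,t,c-1/n))$. By (2),
$$|\varphi_{x,t}(\pi(p)b)-d(x,pt)|\le2r\qquad(p\in G,\ b\in O_t).\tag{4}$$

Fix a left Haar measure on $L$. For each $t\in T$, choose a continuous function $\psi_t\ge0$ of integral $1$ with compact support in $O_t$. Define
$$\Phi_{a,t}(x)=\int_L\varphi_{x,t}(ab)\,\psi_t(b)\,db,\qquad Y=\{\Phi_{a,t}:a\in L,\ t\in T\}\subseteq\mathbb R^J.$$
The definitions and (4) give
$$p\,\Phi_{a,t}=\Phi_{\pi(p)a,t},\qquad \|\Phi_{\pi(p),t}-\iota(pt)\|_\infty\le2r.\tag{5}$$
So $Y$ is a metric space on which $G$ acts by isometries. The action is transitive when $T$ is a single point.

**Lemma 2.5.** *$Y$ is proper.*

*Proof.* We first show that $a\mapsto\Phi_{a,t}$ is continuous. By (5), it is enough to check this at the identity. For $a$ near the identity, $a\operatorname{supp}\psi_t\subseteq O_t$, and
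$$\Phi_{a,t}(x)-\Phi_{1,t}(x)=\int_{O_t}\bigl(\varphi_{x,t}(b)-d(x,t)\bigr)\bigl(\psi_t(a^{-1}b)-\psi_t(b)\bigr)\,db.$$
By (4), the absolute value is at most $2r\|\psi_t(a^{-1}\cdot)-\psi_t\|_1$. This bound is independent of $x$ and tends to $0$ as $a\to1$.

By (5) and (T2), every bounded subset of $Y$ lies in a finite union of sets of the form
$$\{\Phi_{a,t}:a\in\pi(B(j,t,c))\}.$$
These are continuous images of compact sets. ∎

By (T1) and (5), for each $x\in X$ we can choose $q(x)\in Y$ within $5r$ of $\iota(ux)$. Lemma 2.1 gives
$$|d(qx,qx')-d(x,x')|\le 5r+5r+2r.$$
Given $\Phi_{\pi(p),t}\in Y$, choose $x\in X$ within $r$ of $pt$. Then $d(ux,pt)\le r$, so $q(x)$ is within $8r$ of $\Phi_{\pi(p),t}$.

Finally, let $f(g)$ be the isometry of $Y$ given by $ugu\in G$. Then
$$d(q(gx),f(g)q(x))\le10r+d(ugx,ugux)\le10r+d(x,ux)\le12r.$$
This proves Theorem A. ∎

## 3. Proof of Theorem B

We use some standard facts from [7]. The isometry group of a proper space $Y$ is locally compact and second countable, and it acts properly on $Y$. If it acts cocompactly, its orbit maps are coarse equivalences. If in addition $Y$ is quasi-isometric to a geodesic space, then the group is compactly generated and quasi-isometric to $Y$.

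Suppose a connected graph of bounded degree is quasi-isometric to a homogeneous space $X$. Then $X$ is $r$-proper for some $r$. By Theorem A, the graph is quasi-isometric to a proper homogeneous space, and hence to the isometry group of that space. Conversely, a group with a word metric is homogeneous. This proves part (1).

### 3.1. A family of hyperbolic spaces

Let $\Omega$ be an unbounded proper ultrametric space. For each $z\in\Omega$, take a copy of the hyperbolic upper half-plane, with points $(x,h,z)$, where $x\in\mathbb R$ and $h>0$. Glue the copies indexed by $z$ and $z'$ along the horoball $\{h\ge d(z,z')\}$. Let $M(\Omega)$ be the resulting length space. Each bounded subset lies in finitely many half-planes, so $M(\Omega)$ is proper and geodesic.

For $p=(x,h,z)$ and $p'=(x',h',z')$, put
$$\sigma(p,p')=\max\{|x-x'|,\ d(z,z'),\ h,\ h'\}.$$
Then
$$0\le d(p,p')-2\log\frac{\sigma(p,p')}{\sqrt{hh'}}\le1.\tag{6}$$
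For the upper bound, go up to height $\sigma(p,p')$, across, and down. For the lower bound, note that any path from $p$ to $p'$ projects to a path in the hyperbolic plane and reaches height at least $d(z,z')$.

By (6), the Gromov product based at the Busemann function $-\log h$ equals $-\log\sigma$, up to bounded error. Also
$$\sigma(p,p'')\le2\max\{\sigma(p,p'),\sigma(p',p'')\}.$$
So, as for the usual hyperbolic cone [2, §7], $M(\Omega)$ is Gromov hyperbolic. Its boundary is the one-point compactification $(\mathbb R\times\Omega)\cup\{\infty\}$, and the maximum metric on $\mathbb R\times\Omega$ is a visual metric based at $\infty$.

The boundary is a union of circles through $\infty$. It is connected, and $\infty$ is its only cut point.

The next argument is of a kind used by Farb and Mosher [12] and by Dymarz [8].

**Lemma 3.1.** *If $M(\Omega)$ and $M(\Omega')$ are quasi-isometric, then $\Omega$ and $\Omega'$ are bi-Lipschitz equivalent.*

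*Proof.* A quasi-isometry between proper geodesic hyperbolic spaces induces a quasi-Möbius homeomorphism of their boundaries [4, Chapter 5]. Here it preserves the cut point $\infty$, so it restricts to a quasisymmetric homeomorphism $F:\mathbb R\times\Omega\to\mathbb R\times\Omega'$. In particular, for some $\eta\ge1$,
$$d(a,b)\le d(a,c)\ \Longrightarrow\ d(Fa,Fb)\le\eta\, d(Fa,Fc).\tag{7}$$
Since $F$ preserves connected components, $F(x,z)=(F_z(x),\theta(z))$, where $\theta$ is a bijection and each $F_z$ is a homeomorphism of $\mathbb R$.

Fix $z\ne w$, and put $\delta=d(z,w)$ and $\delta'=d(\theta z,\theta w)$. Given $x$, choose $y$ with $F_w(y)=F_z(x)$. Applying (7) to $(x,z)$, $(x,w)$ and $(y,w)$ gives
$$\delta'\le d(F(x,z),F(x,w))\le\eta\delta'.\tag{8}$$
The points $(x+\delta,z)$ and $(x,w)$ are equidistant from $(x,z)$. By (7) and (8),
$$\eta^{-1}\delta'\le|F_z(x+\delta)-F_z(x)|\le\eta^2\delta'.$$
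Since $F_z$ is monotone, the number $s(z)=\limsup_{x\to+\infty}|F_z(x)|/x$ satisfies
$$\eta^{-1}\delta'/\delta\le s(z)\le\eta^2\delta'/\delta.$$
By (8), $F_z-F_w$ is bounded, so $s(z)=s(w)$. Thus $s$ is a finite positive constant, and $\theta$ is bi-Lipschitz. ∎

For an integer $k\ge2$ and a real $c>0$, let $\Omega_{k,c}$ be the set of sequences $(y_j)_{j\in\mathbb Z}$ in $\{0,\dots,k-1\}$ that vanish for all sufficiently negative $j$. The distance between two sequences is $e^{-cj}$, where $j$ is the first index at which they differ.

**Lemma 3.2.** *If $M(\Omega)$ is quasi-isometric to a homogeneous metric space, then $\Omega$ is bi-Lipschitz equivalent to some $\Omega_{k,c}$.*

*Proof.* By Theorem A, as in part (1), $M(\Omega)$ is quasi-isometric to a compactly generated locally compact group $P$. This group is non-elementary hyperbolic, and it fixes the unique cut point of its boundary.

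Caprace, Cornulier, Monod and Tessera [6, Theorem B and §7] prove that such a group acts continuously, properly and cocompactly by isometries on a *millefeuille space* $S[k]$. Here $S$ is a homogeneous negatively curved manifold of dimension $n\ge1$ (a line if $n=1$), and $k\ge1$. The space $S[k]$ is the fibre product, over Busemann functions, of $S$ and the $(k+1)$-regular tree.

The boundary of $S[k]$ is totally disconnected if $n=1$ and is a sphere if $k=1$. Neither is possible for a connected space with a cut point. So $n,k\ge2$, and the boundary is the one-point compactification of $\mathbb R^{n-1}\times\Omega_{k,1}$. Comparing the components of the complement of the cut point gives $n=2$.

Thus $S$ is a rescaled hyperbolic plane, and $S[k]$ is a rescaled $M(\Omega_{k,c})$ for some $c$. Apply Lemma 3.1. ∎

Because $M(\Omega)$ is hyperbolic, the reduction to a locally compact group in this lemma can also be obtained from [19]. Theorem A supplies it without any curvature assumption.

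### 3.2. The examples

Give $\mathbb Q_2\times\mathbb Q_3$ the maximum of the standard $2$-adic and $3$-adic metrics. The next proof uses the measure-linearity method of Cooper's appendix to [12].

**Lemma 3.3.** *$\mathbb Q_2\times\mathbb Q_3$ is not bi-Lipschitz equivalent to any $\Omega_{k,c}$.*

*Proof.* Suppose $\theta:\mathbb Q_2\times\mathbb Q_3\to\Omega_{k,c}$ is a $C$-bi-Lipschitz bijection.

For $n\ge0$, let $\mathcal B_n$ be the partition of $B_0=\mathbb Z_2\times\mathbb Z_3$ into closed balls of radius $2^{-n}$. Each has Haar measure
$$\mu(B)=2^{-n}3^{-a_n},\qquad a_n=\lceil n\log_32\rceil.$$
Let $\mu'$ be the measure on $\Omega_{k,c}$ giving mass $k^{-j}$ to each closed ball of radius $e^{-cj}$.

Let $j_n$ be the least integer with $e^{-cj_n}\le2^{-n}/C$. For $B\in\mathcal B_n$, the set $\theta(B)$ is a union of balls of radius $e^{-cj_n}$, and it has diameter at most $C2^{-n}$. So the number $m(B)$ of these balls lies between $1$ and a constant $m_0$ independent of $n$ and $B$. Put
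$$D(B)=\frac{\mu'(\theta B)}{\mu(B)}=m(B)\,k^{-j_n}\,2^n\,3^{a_n}.\tag{9}$$

Call the members of $\mathcal B_{n+1}$ inside $B$ its *children*. Then $D(B)$ is the average of $D$ over the children of $B$. The values of $D$ on $\mathcal B_n$ differ by a factor of at most $m_0$, and their average is $D(B_0)$. Hence $D^*=\sup D$ is finite.

The sequences $j_n$ and $a_n$ have bounded increments. By (9), the ratios $D(B')/D(B)$, for $B'$ a child of $B$, therefore form a finite set. Choose $\varepsilon>0$ so that none lies in $(1,1+\varepsilon)$. Then choose $B$ with $(1+\varepsilon)D(B)>D^*$.

No child of $B$ can have a larger value of $D$ than $B$ does. By the averaging property, all its children have the value $D(B)$. By induction, so do all its descendants.

Take $2$-adic and $3$-adic valuations in (9) along a chain of descendants. This gives
$$n=v_2(k)\,j_n+O(1),\qquad a_n=v_3(k)\,j_n+O(1).$$
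So $v_2(k)\ne0$, and $\log_32=\lim a_n/n=v_3(k)/v_2(k)$ is rational. This is a contradiction. ∎

For $\alpha>0$, let $\Omega^\alpha$ be $\mathbb Q_2\times\mathbb Q_3$ with its metric raised to the power $\alpha$. Put $M_\alpha=M(\Omega^\alpha)$.

A bi-Lipschitz equivalence $\Omega^\alpha\to\Omega_{k,c}$ would also be one from $\Omega^1$ to $\Omega_{k,c/\alpha}$. By Lemmas 3.2 and 3.3, $M_\alpha$ is not quasi-isometric to any homogeneous metric space. The Hausdorff dimension of $\Omega^\alpha$ is $2/\alpha$, so by Lemma 3.1 the spaces $M_\alpha$ are pairwise non-quasi-isometric.

It remains to prove rough transitivity. Fix a point $(x_0,t,z_0)\in M_\alpha$. Choose integers $m,n$ with
$$2^m\le t^{1/\alpha}<2^{m+1},\qquad 3^n\le t^{1/\alpha}<3^{n+1}.$$
The bijection $\Delta_t(y,y')=(2^{-m}y,3^{-n}y')$ multiplies distances in $\Omega^\alpha$ by factors in $[3^{-\alpha}t,t]$. Hence
$$(x,h,z)\longmapsto(tx+x_0,\ th,\ \Delta_tz+z_0)$$
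is a well-defined surjection of $M_\alpha$. It sends $(0,1,0)$ to $(x_0,t,z_0)$. By (6), it changes distances by at most $C_\alpha=1+2\alpha\log3$.

Put $R=C_\alpha+1$. Take a maximal $R$-separated subset of $M_\alpha$, and join its points when their distance is at most $3R$. The resulting connected graph is quasi-isometric to $M_\alpha$. The maps above and their quasi-inverses show that it is roughly transitive.

Under those maps, the neighbours of any vertex lift to a $1$-separated subset of the ball of radius $3R+C_\alpha$ about $(0,1,0)$. This ball is compact, so the degrees are bounded. This proves Theorem B. ∎

## 4. Proof of Theorem C

### 4.1. Part (1)

We first make the quasi-action isometric at the cost of properness, by a standard device (compare [17]). On $\Gamma\times X$, put
$$d'((g,x),(h,y))=\sup_{k\in\Gamma}d((kg)\cdot x,(kh)\cdot y).$$
This pseudometric is invariant under left multiplication in the first coordinate, and
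$$d(g\cdot x,h\cdot y)\le d'((g,x),(h,y))\le\lambda\, d(g\cdot x,h\cdot y)+3c.$$
Let $X'$ be the associated metric space. The map $(g,x)\mapsto g\cdot x$ is a quasi-conjugacy from $X'$ to $X$. In particular, $X'$ is $r$-proper for some $r$.

Apply Theorem A to $X'$, obtaining $Y$, $q$ and a map $f:\Gamma\to\operatorname{Isom}(Y)$. On $q(X')$, the isometries $f(g)f(h)$ and $f(gh)$ differ by at most $36r$. Since $q(X')$ is $12r$-dense,
$$d(f(g)f(h)y,f(gh)y)\le60r\qquad(y\in Y).\tag{10}$$
Similarly, $f(1)$ has displacement at most $36r$. So $f$ is a quasi-action by isometries, and $q$ is a quasi-conjugacy. ∎

### 4.2. Part (2)

We use the following known consequence of the Grosser–Moskowitz structure theorem [14, Theorem 3.20]. It is derived in this form in the proof of [15, Proposition C.3].

**Fact 4.1.** *Let $K$ be a compact, conjugation-invariant subset of a locally compact group $P$, and let $A$ be the closed subgroup it generates. Then $A$ has a compact subgroup $W$, normal in $P$, with $A/W\cong\mathbb R^m\times\mathbb Z^n$.*

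For a proper space $Y$, this applies to $P=\operatorname{Isom}(Y)$ and
$$K=\{a\in P:a\text{ has displacement at most }60r\}.\tag{11}$$

**(b) implies (a).** Apply part (1) to a cobounded quasi-action. Then $P$ acts cocompactly on $Y$. By (10), every $f(gh)^{-1}f(g)f(h)$ lies in $K$.

By (b), each element of $K$ generates a relatively compact subgroup. The group $A/W$ has no nontrivial compact subgroups, so $K\subseteq W$. Hence $f$ induces a homomorphism $\Gamma\to P/W$, and thus an isometric action on the proper space $Y/W$.

The $W$-orbits have uniformly bounded diameter, because $W$ is compact and normal and $P$ acts cocompactly. So $Y\to Y/W$ is a quasi-conjugacy.

**(a) implies (b).** Suppose that $Y$ is as in (b), and that $s\in P=\operatorname{Isom}(Y)$ has finite displacement and unbounded orbits. By Weil's lemma, a cyclic subgroup of a locally compact group is either relatively compact or closed and discrete. So a set of powers of $s$ has bounded orbits exactly when its exponents are bounded.

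Let $F$ be the free group on $a,b$. For a reduced word $w$, let $\chi(w)$ be the number of occurrences of $ab$ minus the number of occurrences of $b^{-1}a^{-1}$. This is a Brooks quasimorphism [3]. It satisfies
$$\chi(w^{-1})=-\chi(w),\qquad \sup_{v,w}|\chi(vw)-\chi(v)-\chi(w)|<\infty,\qquad \chi((aba^{-1}b^{-1})^n)=n.$$

Let $\Gamma=P*F$ be the abstract free product. As in Rolli's construction [21], define $f:\Gamma\to P$ on the factors by $f(p)=p$ and $f(w)=s^{\chi(w)}$, and extend it multiplicatively along normal forms.

When two normal forms are multiplied, syllables that cancel also cancel under $f$. After this cancellation, at most one pair of syllables merges. So $f(gh)^{-1}f(g)f(h)$ is conjugate to a power of $s$ with uniformly bounded exponent. Thus $f$ is a cobounded quasi-action on $Y$, and it transfers to $X$.

Suppose it were quasi-conjugate to an isometric action $\rho$ on a proper space. For $S\subseteq F$, the set $\rho(S)$ would then be relatively compact exactly when $\chi$ is bounded on $S$.

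Now $\chi$ is bounded on the conjugacy classes of $a$ and $b$. So $\overline{\rho(F)}$ is topologically generated by a compact conjugation-invariant set. By Fact 4.1, $\rho([F,F])$ is relatively compact. But $\chi$ is unbounded on $[F,F]$, a contradiction. ∎

## 5. Proof of Theorem D

We first recall why $\Gamma$ has a coarsely bounded identity neighbourhood. Let $U$ witness bounded geometry, and put $U'=\overline{U^{-1}U}$. If $U'$ had empty interior, we could choose $g_n\to1$ with $g_n\notin\bigcup_{i<n}g_iU'$. The set $\{g_n\}$ would be relatively compact, hence coarsely bounded. Yet each left translate of $U$ would contain at most one $g_n$. So the coarsely bounded set $U'$ has nonempty interior.

By [22, Theorem 2.38], $\Gamma$ therefore has a compatible left-invariant metric $d$ whose bounded sets are exactly the coarsely bounded sets. The space $(\Gamma,d)$ is homogeneous and $r$-proper for some $r$.

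Apply Theorem A, and restrict $f$ to the left translations. We obtain a proper homogeneous space $Y$ and a map $f:\Gamma\to P=\operatorname{Isom}(Y)$. The orbit map $a\mapsto a\,q(1)$ is a coarse equivalence $P\to Y$, and $f(g)q(1)$ is within $12r$ of $q(g)$. So $f$ is a coarse equivalence.

Take $K$ as in (11), and take $A$ and $W$ from Fact 4.1. Put
$$L=P/W,\qquad V=A/W.$$
Since $W$ is compact, the composite $\Gamma\to L$ is still a coarse equivalence. By (10), its multiplicative errors lie in the image of $K$, which is a compact subset of $V$. This proves (1).

For (2), let $g_i\to1$ in $\Gamma$. For every $x\in\Gamma$,
$$d(f(g_i)q(x),q(x))\le24r+d(g_ix,x)\longrightarrow24r.$$
So the sequence $f(g_i)$ is relatively compact in $P$. Each of its cluster points has displacement at most $48r$, and so lies in $K\subseteq A$. Hence the image of $g_i$ in $P/A=L/V$ tends to the identity, which proves continuity.

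Finally, if this homomorphism is trivial, the coarse equivalence $\Gamma\to L$ takes values in the closed subgroup $V$. Then $\Gamma$ is coarsely equivalent to $V$, and hence to $\mathbb Z^{m+n}$. ∎
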